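\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\inv}{^{-1}}
\newcommand{\mat}[1]{\begin{bmatrix} #1 \end{bmatrix}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
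\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Closed geodesics, quadratic fields, and the homology of compact Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a congruence subgroup of the norm one group of an indefinite quaternion division algebra over $\Q$, and let $K$ be a real quadratic field that embeds in the algebra. We prove that the closed geodesics belonging to $K$ generate $H_1(\Gamma,\Z)$ except for a finite congruence quotient. In particular, a weight 2 eigenform on a compact Shimura curve whose mod $\fp$ Galois representation is absolutely irreducible has a period attached to $K$ that is nonzero modulo $\fp$. This holds for every such $K$ and $\fp$.

We prove the same result for the compact arithmetic hyperbolic 3-manifolds defined over imaginary quadratic fields, torsion classes included, up to a cyclic group of order at most $6$. The proofs are unconditional. They rest on a family of polynomial identities, obtained by factoring quaternionic polynomials.
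\end{abstract}
\maketitle

\section{Introduction}\label{intro}

In this paper, we ask how much of the first homology of a compact arithmetic surface or 3-manifold is carried by the closed geodesics that belong to a single quadratic field.

Let $F$ be $\Q$ or an imaginary quadratic field. Let $D$ be a quaternion division algebra over $F$, and let $K\subset D$ be a quadratic extension of $F$. If $F=\Q$, assume that $K$ is real, so that $D$ is indefinite. Let $G=\SL_1(D)$, and let $\A_f$ be the ring of finite adeles of $F$. A congruence subgroup is a group $\Gamma=G(F)\cap\bar\Gamma$ with $\bar\Gamma\subset G(\A_f)$ compact and open. It acts on the hyperbolic plane if $F=\Q$, and on hyperbolic 3-space otherwise. The quotient is compact.

\begin{definition}
An element $\gamma\in G(F)$ is \emph{toric} if $F[\gamma]$ is isomorphic to $K$ over $F$. Let $Q_K(\Gamma)$ be the quotient of $H_1(\Gamma,\Z)=\Gamma^{ab}$ by the subgroup generated by the toric elements of $\Gamma$. Let $Q_K(\bar\Gamma)$ be the quotient of the finite group $\bar\Gamma^{ab}$ by the subgroup generated by the same elements.
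\end{definition}

The toric elements of infinite order correspond to the closed geodesics attached to the orders of $K$. The group $Q_K(\bar\Gamma)$ records the congruence conditions satisfied by all toric elements, and $Q_K(\Gamma)$ maps onto it. Our main theorem says that there is essentially no other obstruction.

\begin{theorem}\label{main}
Let $\Gamma\subset G(F)$ be a congruence subgroup. Then $Q_K(\Gamma)$ is finite.
\begin{enumerate}
\item If $F=\Q$, the map $Q_K(\Gamma)\to Q_K(\bar\Gamma)$ is an isomorphism.
\item If $F$ is imaginary quadratic, its kernel is cyclic, of order dividing the number of roots of unity in $F$.
\end{enumerate}
\end{theorem}

For $F=\Q$, we draw the following consequences in Section~\ref{forms}.
\begin{itemize}
\item On the Shimura curve $X$ of discriminant $\Delta$ and Eichler level $N_0$, the geodesics belonging to $K$ span $H_1(X,\F_p)$ for all $p$ outside an explicit finite set that does not depend on $K$.
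\item A weight 2 eigenclass that is nonzero modulo $\fp$, and whose mod $\fp$ Galois representation is absolutely irreducible, has a toric period that is nonzero modulo $\fp$.
\end{itemize}

By a theorem of Waldspurger \cite{W}, the squares of character sums of toric periods are essentially the central values of $L$-functions twisted by ring class characters of $K$. For imaginary quadratic $K$ over $\Q$, the cycles are CM points, and their nontriviality modulo a prime is the subject of the work of Cornut \cite{C} and Vatsal \cite{V}. They use the distribution of CM points of large conductor. When $K$ is real, a period is an integral along an entire geodesic, and equidistribution does not determine its residue class.

For modular curves, Ash and Yasaki \cite{AY} proved under the Generalized Riemann Hypothesis that the geodesics of one real quadratic field generate the cuspidal homology of $\Gamma_1(N)$. Their proof uses unipotent matrices, and a division algebra has none. Goldman and Millson \cite{GM} and Bekki and Sakamoto \cite{BS} study the span of hyperbolic cycles in higher weight, with all quadratic fields allowed at once. We know of no earlier result on compact quotients that treats a given field modulo a given prime.

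We now describe the proof. If $H\in D$ satisfies $H^2=d$, where $K=F(\sqrt d)$, then a unit $X=c+s\sqrt d$ of norm one gives an element $X_H=c+sH$ of $G(F)$. We look for sequences $H_1,\dots,H_m$ for which the product $X_{H_1}\cdots X_{H_m}$ has its eigenvalues in $K$, whatever $X$ is. We call them polygons. Section~\ref{prelim} contains the definitions. In Section~\ref{dress} we construct a transformation that makes new polygons from old ones. In Section~\ref{corner} we iterate it until the first and last sides of a polygon can be prescribed.

If a homomorphism kills the toric elements, then each polygon gives a linear relation with one term for each vertex. In Section~\ref{invariance} we isolate one vertex by averaging over powers of $X$. This shows that the homomorphism is invariant under $G(F_\fl)$ for many primes $\fl$. Section~\ref{proofmain} finishes the proof with the help of two theorems of Prasad and Rapinchuk.

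Several ingredients have a history. Words in $\SL_2(\Z)$ with long periodic blocks whose eigenvalues stay in one field were found by Wilson \cite{Wi} and McMullen \cite{Mc}. The factorization of quaternionic polynomials is classical \cite{GoM,HSS}. Our transformation is an arithmetic form of the Darboux transformation of polygons in discrete differential geometry \cite{PSW}. The plan of proving that a quotient of the congruence kernel is central comes from the congruence subgroup problem \cite{S}. Rajan and Venkataramana \cite{RV} applied it to the restriction of $H^1$ to semisimple subgroups.

\section{Preliminaries on quaternions and polygons}\label{prelim}

Write $K=F(\sqrt d)$ and $D=K\oplus Kj$, where $j^2=\kappa\in F^\times$ and $j\alpha=\bar\alpha j$ for $\alpha\in K$. We identify $D\otimes_FK$ with $M_2(K)$ by
\[
\alpha+\beta j\longmapsto\mat{\alpha&\kappa\beta\\ \bar\beta&\bar\alpha}.
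\]
From now on $\sqrt d$ denotes a scalar, and we write $H_0=\diag(\sqrt d,-\sqrt d)$ for the corresponding element of $D$. Let $D^0$ be the trace zero part of $D$.

Let $F'$ be either $F$ or the rational function field $F(w)$. Then $D'=D\otimes F'$ is a division algebra and $K'=K\otimes F'$ is a field. Counting dimensions, we see that $K'^2$ is a free $D'$-module of rank one. Put
\[
\cS(F')=\{H\in D' : H^2=d\}.
\]
This is the set of $F'$-points of an affine quadric surface $\cS$ in $D^0$. For $H\in\cS(F')$, let $z^\pm(H)\in\PP^1(K')$ be the eigenline of $H$ with eigenvalue $\pm\sqrt d$. Thus $z^+(H_0)=\infty$ and $z^-(H_0)=0$.

\begin{lemma}\label{lines}
The maps $z^+$ and $z^-$ are bijections from $\cS(F')$ to $\PP^1(K')$. An element of $D'$ that preserves $z^+(H)$ lies in $F'[H]$.
\end{lemma}

\begin{proof}
Given $v\ne0$ in $K'^2$, there is a unique $H\in D'$ with $Hv=\sqrt d\,v$. It depends only on the line $K'v$, and $(H^2-d)v=0$ forces $H^2=d$. The same argument applies to $z^-$. If $Yv=(x+y\sqrt d)v$ with $x,y\in F'$, then $Y=x+yH$.
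\end{proof}

\begin{definition}
A \emph{polygon} over $F'$ is a sequence $(H_1,\dots,H_m)$ in $\cS(F')$ such that
\begin{equation}\label{poly}
\Trd\big((1+sH_1)\cdots(1+sH_m)\big)=(1+s\sqrt d)^m+(1-s\sqrt d)^m,
\end{equation}
where $s$ is a central variable. The $H_i$ are its \emph{sides}, and the sums $V_i=H_1+\dots+H_i$, for $0\le i\le m$, are its \emph{vertices}. Its $i$-th \emph{edge} is the set of rational convex combinations of $V_{i-1}$ and $V_i$. Its \emph{axis} is $J=V_m/m$.
\end{definition}

The coefficient of $s^2$ in \eqref{poly} shows that $J^2=d$. For $X=c+s\sqrt d$, put $X_H=c+sH$. After homogenizing, \eqref{poly} reads
\begin{equation}\label{homog}
\Trd(X_{H_1}\cdots X_{H_m})=X^m+\bar X^m.
\end{equation}
Therefore a polygon remains a polygon if we conjugate all its sides by one element of $D'^\times$, permute its sides cyclically, or repeat every side $k$ times.

\begin{lemma}\label{factor}
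Let $m\ge1$, and let $B\in D'[s]$ have degree at most $m$. Suppose that $B(0)=1$, $\Nrd B=(1-ds^2)^m$ and $B(1/\sqrt d)\ne0$. Then
\[
B=(1+sH_1)\cdots(1+sH_m)
\]
for unique $H_i\in\cS(F')$. The matrix $B(1/\sqrt d)$ has image $z^+(H_1)$ and kernel $z^-(H_m)$.
\end{lemma}

\begin{proof}
The matrix $1+H/\sqrt d$ has image $z^+(H)$ and kernel $z^-(H)$. So the last assertion holds for any factorization, and it determines $H_1$. Conversely, $B(1/\sqrt d)$ has rank one, and Lemma~\ref{lines} gives an $H_1$ for which $z^+(H_1)$ is its image. Then $(1-sH_1)B$ vanishes at $1/\sqrt d$, so it equals $(1-ds^2)B_1$ with $B_1\in D'[s]$. Hence $B=(1+sH_1)B_1$, and we continue with $B_1$.
\end{proof}

The same algorithm applies in $M_2(\C)[s]$ as long as, at each stage, the images of $B(1/\sqrt d)$ and $B(-1/\sqrt d)$ are two distinct lines. They are then the two eigenlines of $H_1$. This is a Zariski open condition, and where it holds, the $H_i$ are unique and are regular functions of $B$.

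\section{A transformation of polygons}\label{dress}

Let $M=2n+1$ be a prime that is unramified in $K$, and put
\[
\Phi(s)=\frac{(1+s\sqrt d)^M-(1-s\sqrt d)^M}{2M\sqrt d\,s}\in F[s],
\qquad y=\frac{1+s\sqrt d}{1-s\sqrt d}.
\]
The polynomial $\Phi$ has degree $2n$, and $\Phi(0)=1$. Its roots are the points $s_\zeta$ at which $y$ equals a primitive $M$-th root of unity $\zeta$. So $L=F[s]/(\Phi)$ is a field, and it contains $y+y\inv=\zeta+\zeta\inv$.

\begin{lemma}
The prime $M>3$ can be chosen so that $L$ splits $D$.
\end{lemma}

\begin{proof}
Let $q$ run over the rational primes below the primes at which $D$ ramifies. The numbers $2^{1/4}$ and $\sqrt q$, for odd $q$, generate independent quadratic extensions of $\Q(\mu_{32})$. By Chebotarev's theorem, there are infinitely many primes $M\equiv1\bmod 32$ modulo which no $q$ is a fourth power. The order of each $q$ modulo $M$ is then divisible by $16$. Hence $F(\zeta+\zeta\inv)/F$ has even local degree at every prime at which $D$ ramifies. As $D$ is split at infinity, this field splits $D$.
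\end{proof}

Fix such an $M$.

\begin{definition}
A \emph{dressing polynomial} is an $A\in D[s]$ of degree at most $n$ with $A(0)=1$ and $\Nrd A=\Phi$.
\end{definition}

Let $A$ be a dressing polynomial. The matrix $a=A(1/\sqrt d)\in M_2(K)$ is invertible. The quaternionic conjugate $A^*$ is also a dressing polynomial, and $A^*(1/\sqrt d)$ is a scalar multiple of $a\inv$.

For $H\in\cS(F')$ we have $(1+sH)^M=C(s)+Ms\Phi(s)H$, where $C\in F[s]$ is even. Therefore
\begin{equation}\label{conj}
A\,(1+sH)^MA\inv=C(s)+Ms\,AHA^*
\end{equation}
is a polynomial. It satisfies the hypotheses of Lemma~\ref{factor} with $m=M$, and it has the same trace as $(1+sH)^M$. Its factors thus form a polygon
\[
A*H=(H^{(1)},\dots,H^{(M)}).
\]
The coefficient of $s$ in \eqref{conj} shows that the axis of $A*H$ is $H$. Setting $s=1/\sqrt d$ gives
\begin{equation}\label{ends}
z^+(H^{(1)})=a\,z^+(H),\qquad z^-(H^{(M)})=a\,z^-(H).
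\end{equation}

\begin{lemma}\label{transform}
Let $(H_1,\dots,H_m)$ be a polygon over $F'$, and let $k\ge1$. Replace each side $H_i$ by $k$ consecutive copies of the sequence $A*H_i$. The result is a polygon with the same axis.
\end{lemma}

\begin{proof}
The product attached to the new sequence is $A\prod_i(1+sH_i)^{kM}A\inv$, and the sum of its sides is $kMV_m$.
\end{proof}

\begin{definition}
We say that $A$ is \emph{transverse} at $H\in\cS(F)$ if no three of the vertices $V_0,\dots,V_{M-1}$ of $A*H$ have images on one line in the plane $D^0/FH$.
\end{definition}

\begin{theorem}\label{exist}
There exist a dressing polynomial $A$ and a nonempty Zariski open set $\cU\subset\cS$ such that both $A$ and $A^*$ are transverse at every $H\in\cU(F)$.
\end{theorem}

\begin{proof}
Embed $K$ in $\C$. Given a tuple of lines $c=(c_\zeta)\in\PP^1(\C)^{2n}$, consider the equations
\begin{equation}\label{system}
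A(s_\zeta)\,c_\zeta=0\quad\text{for all }\zeta,
\end{equation}
where $A\in M_2(\C)[s]$ has degree at most $n$ and $A(0)=1$. These are $4n$ linear equations in $4n$ unknowns, and any solution has determinant $\Phi$.

Fix one root $\xi$, and let $\xi'=\xi^{-2}\ne\xi$. Divide the roots $\zeta$ into two sets $Z_1\ni\xi'$ and $Z_2\ni\xi$ of size $n$. Let $c^0_\zeta$ be the $i$-th coordinate axis for $\zeta\in Z_i$. At $c^0$, the system has the unique solution $\diag(P_1,P_2)$, where $P_i=\prod_{\zeta\in Z_i}(1-s/s_\zeta)$. This solution commutes with $H_0$, so all the sides of $A*H_0$ equal $H_0$. By the remark after Lemma~\ref{factor}, $A$ and the sides of $A*H_0$ are rational functions of $c$, regular at $c^0$.

We compute the effect of moving $c_\xi$ alone. For a suitable local coordinate $\delta$, the solution is
\[
A=\mat{P_1&\rho P_2\\0&P_2},\qquad \rho=\delta\,\frac{y-1}{y-\xi}.
\]
We have $1+sH_0=(1-s\sqrt d)\diag(y,1)$, and
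\[
A\mat{y^M&0\\0&1}A\inv=\mat{y^M&(1-y^M)\rho\\0&1}
=\prod_{i=1}^M\mat{y&(1-y)\delta\xi^{-i}\\0&1}.
\]
Hence $H^{(i)}=H_0-2\sqrt d\,\delta\xi^{-i}E_{12}$, where $E_{12}$ is the usual matrix unit. If we move $c_{\xi'}$ alone, then $A$ is lower triangular with lower left entry $\delta'P_1(y-1)/(y-\xi')$. The same calculation gives $H^{(i)}=H_0+2\sqrt d\,\delta'\xi'^{\,i-1}E_{21}$.

Now move both lines, with $\delta'=\delta$. Modulo $H_0$, the $i$-th vertex has coordinates
\[
\delta\,\big(c_1(\xi^{-i}-1),\ c_2(\xi^{-2i}-1)\big)+O(\delta^2),
\]
with nonzero constants $c_1,c_2$. The leading terms are $M$ distinct points of a parabola. So none of the determinants that express the collinearity of three vertices vanishes identically in $c$. It follows that $A$ is transverse at $H_0$ for all $c$ in a nonempty Zariski open set. The map that sends $c$ to the tuple of kernels of the $A^*(s_\zeta)$ is a birational involution, since it takes $c^0$ to the analogous point with $Z_1$ and $Z_2$ exchanged. After shrinking the open set, $A^*$ is therefore transverse at $H_0$ too.

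Since $L$ splits $D$, the two-dimensional left ideals of $D\otimes L$ are parametrized by $\PP^1(L)$. Through the $2n$ embeddings of $L$ in $\C$ over $F$, each such ideal gives a tuple $c$, and these tuples are Zariski dense. For them the system \eqref{system} is defined over $F$, so its solution lies in $D[s]$ when it is unique. Choose one of them in our open set. Finally let $H$ vary. The finitely many conditions we have used are open in $H$, and they hold at $H_0$.
\end{proof}

We fix $A$, $\cU$ and $a=A(1/\sqrt d)$ for the rest of the paper.

\section{Polygons with a prescribed corner}\label{corner}

We need polygons whose first and last sides stay fixed while the axis moves.

\begin{definition}\label{movable}
Let $(H_1,\dots,H_m)$ be a polygon over $F'=F(w)$ with axis $J$. Let $\pi$ be the projection of $D^0\otimes F'$ onto its quotient by $F'J$. The polygon is \emph{movable} if
\begin{enumerate}
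\item[(a)] $H_1$ and $H_m$ lie in $\cS(F)$;
\item[(b)] $z^+(J)$ is a nonconstant fractional linear function of $w$;
\item[(c)] for $2\le i\le m-1$, the image under $\pi$ of the $i$-th edge does not contain $0$.
\end{enumerate}
A pair in $\PP^1(K)^2$ is \emph{realized} if it equals $(z^+(H_1),z^-(H_m))$ for some movable polygon.
\end{definition}

By (b), the map $\pi$ is injective on $D^0$. By (a) and (b), $m\ge3$. So (c) implies that $\pi(V_i)\ne0$ for $0<i<m$. The set of realized pairs is stable under $D^\times$.

\begin{lemma}\label{start}
The pair $(\infty,0)$ is realized.
\end{lemma}

\begin{proof}
Take $H\in\cU(F)$ and consider $A*H$. In the plane $D^0/FH$, its first edge meets each other edge in at most one point. So there is a fraction $i/k\in(0,1)$ such that $(i/k)H^{(1)}$ lies on no other edge there. Repeat every side $k$ times and move the first $i$ sides to the end. We obtain a polygon with axis $H$ that begins and ends with $H^{(1)}$ and satisfies (c).

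Conjugate it by $w+H^{(1)}$. This preserves (a) and (c), and $z^+(J)$ becomes $(w+H^{(1)})z^+(H)$. This is not constant, because $H^{(1)}\ne\pm H$. Finally, $H^{(1)}$ is conjugate to $H_0$ under $D^\times$.
\end{proof}

\begin{lemma}\label{step}
Suppose that $(x,x')$ is realized by a movable polygon whose first and last sides lie in $\cU(F)$. Then $(ax,ax')$ and $(a\inv x,a\inv x')$ are realized.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{transform} with $k$ large. By \eqref{ends}, it remains to check (c).

Let $2\le i\le m-1$. Every point on the edges that replace $H_i$ has the form $kMP+P'$, where $P$ is on the $i$-th edge of the old polygon and $P'$ is on an edge of $A*H_i$. The images under $\pi$ of all such $P$ and $P'$ lie in a finite-dimensional $\Q$-vector space. For any norm on it, $\pi(P)$ is bounded away from $0$ and $\pi(P')$ is bounded. So $\pi(kMP+P')\ne0$ if $k$ is large.

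The edges that replace $H_1$ lie in $D^0$, where $\pi$ is injective. By transversality, they meet the line $FH_1$ only at the vertices $hMH_1$, $0\le h\le k$. Hence only the first of them contains $0$. The edges that replace $H_m$ are treated in the same way, after subtracting the last vertex, which $\pi$ kills.

For the second pair, use $A^*$ in place of $A$.
\end{proof}

In the rest of this section we regard $K$, $K^2$ and the group $K^1$ of elements of relative norm one as the $F$-points of irreducible varieties over $F$. ``Almost all'' means all points outside a proper Zariski closed subset. Let
\[
\mathcal X=\{x\in K : (\infty,x)\text{ is realized}\}.
\]
Then $0\in\mathcal X$. The action of the diagonal subgroup of $D^\times$ shows that $K^1\mathcal X=\mathcal X$.

Let $\eta(v)=v_1\bar v_1-\kappa v_2\bar v_2$, so that $\eta(ge_1)=\Nrd g$ for $g\in D$. Given $v\in K^2\setminus\{0\}$, write $v=ge_1$ and $av=g'e_1$ with $g,g'\in D^\times$. The matrix $b_v=g'^{-1}ag$ fixes $e_1$. It therefore acts on $K=\PP^1(K)\setminus\{\infty\}$ by
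\begin{equation}\label{mult}
b_v(x)=\lambda_vx+\mu_v,\qquad \lambda_v=\frac1{\det b_v}=\frac{\eta(av)}{\eta(v)\det a}.
\end{equation}
Call $v$ \emph{admissible} if the lines $Kv$ and $Kav$ lie in $z^+(\cU(F))$. Say that $b_v$ \emph{applies at} $x$ if $gx$ and $agx$ lie in $z^-(\cU(F))$. Almost all $v$ are admissible. A given $b_v$ applies at almost all $x$, and at a given $x$, the map $b_v$ applies for almost all $v$. If $v$ is admissible and $b_v$ applies at $x$, then Lemma~\ref{step} gives
\begin{equation}\label{iff}
x\in\mathcal X\iff b_v(x)\in\mathcal X.
\end{equation}

If $v$ is admissible, then $\mu_v\ne0$. Indeed, let $H=gH_0g\inv$. By \eqref{ends}, $H^{(1)}=g'H_0g'^{-1}$, and $\mu_v=0$ would mean that $H^{(M)}=H^{(1)}$. Then $V_{M-1}$, $V_0$ and $V_1$ would be collinear modulo $H$.

Let $\mathcal B$ be the group of affine maps of $K$ generated by $K^1$ and the $b_v$ with $v$ admissible. Let $I\subset K$ be its group of translations.

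\begin{lemma}\label{IinX}
The group $I$ is nonzero and is contained in $\mathcal X$.
\end{lemma}

\begin{proof}
Let $x_0\in I$. Choose an admissible $v$ such that $b=b_v$ applies at $0$ and at $x_0$. For $\nu,\nu'\in K^1$, the map $\nu'^{-1}\nu\inv b\inv\nu b\nu'$ is translation by
\[
t=\nu'^{-1}(1-\nu\inv)\mu_v/\lambda_v.
\]
In particular $I\ne0$. Let $x$ be $0$ or $x_0$. The map $b$ applies at $\nu'x$ and at $b\inv\nu b\nu'x$ when $\nu=\nu'=1$, and hence for almost all $(\nu,\nu')$. For those pairs, \eqref{iff} shows that $x\in\mathcal X$ if and only if $x+t\in\mathcal X$.

Translation by $x_0$ is a fixed word in the generators of $\mathcal B$. So for almost all $t\in K$, we have $t\in\mathcal X$ if and only if $x_0+t\in\mathcal X$. The map $(\nu,\nu')\mapsto t$ is dominant, so one pair satisfies all these requirements. Starting from $0\in\mathcal X$, we find in turn that $t$, $x_0+t$ and $x_0$ lie in $\mathcal X$.
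\end{proof}

\begin{theorem}\label{prescribed}
There is a congruence subgroup $\Gamma^*\subset G(F)$ such that for every $\gamma\in\Gamma^*$, some movable polygon has first side $H_0$ and last side $\gamma H_0\gamma\inv$.
\end{theorem}

\begin{proof}
The group $I$ is a module over the ring $\cO\subset K$ generated by $K^1$ and the $\lambda_v^{\pm1}$ with $v$ admissible. If $\nu=(x+\sqrt d)/(x-\sqrt d)$ with $x\in F^\times$, then $(\nu-1)/(\nu+1)=\sqrt d/x$. So $\cO\otimes\Q=K$, and $\cO$ contains an order of $K$.

We claim that all but finitely many rational primes $q$ are invertible in $\cO$. If $q$ is not, then $\cO$ lies in the valuation ring of a prime $\mathfrak Q$ of $K$ above $q$, and all the generators of $\cO$ are units at $\mathfrak Q$. Because of $K^1$, the prime $\mathfrak Q$ is not split over $F$.

The Hermitian forms $\eta$ and $\eta\circ a$ are not proportional. Otherwise $b_v$ would preserve the orthogonal complement of $e_1$, and $\mu_v$ would vanish. So modulo all but finitely many inert primes $\mathfrak Q$, they are nondegenerate and not proportional. A nondegenerate binary Hermitian form over a finite field is determined up to a scalar by its isotropic lines. Hence there is an integral $v$ for which $\mathfrak Q$ divides $\eta(v)$ but not $\eta(av)$. A residue class is Zariski dense, so we may take $v$ admissible. By \eqref{mult}, $\lambda_v$ is not a unit at $\mathfrak Q$. This proves the claim.

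It follows that there is a nonempty finite set of primes such that $I$ contains every element of $K$ that is sufficiently close to $0$ at those primes. If $\gamma=\alpha+\beta j$ lies in a small enough congruence subgroup, then $z^-(\gamma H_0\gamma\inv)=\kappa\beta/\bar\alpha$ is such an element. Now apply Lemma~\ref{IinX}.
\end{proof}

Let $\fl$ be a prime of $F$ that splits in $K$. Embed $K$ in $F_\fl$, so that $D\otimes F_\fl=M_2(F_\fl)$.

\begin{lemma}\label{special}
Let $(H_1,\dots,H_m)$ be a movable polygon. For all but finitely many $z\in\PP^1(F_\fl)$, there is a $w_0\in F_\fl$, not a pole of any side, such that $V_m(w_0)$ preserves the line $z$, and $V_i(w_0)$ does not preserve it for $0<i<m$.
\end{lemma}

\begin{proof}
For $0<i<m$, the vertex $V_i$ has trace zero and is not in $F'J$. By Lemma~\ref{lines}, it does not preserve $z^+(J)$. This remains true at all but finitely many values of $w$. By (b), the map $w\mapsto z^+(J(w))$ is a bijection of $\PP^1(F_\fl)$.
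\end{proof}

\section{Homomorphisms that kill the toric elements}\label{invariance}

Fix an integer $N\ge1$. Let $\fl$ be a prime of $F$ that splits in $K$, with $F_\fl=\Q_\ell$ and $\ell\nmid2N$. Let
\[
\Gamma=G(F)\cap(U_\fl\times U^\fl),
\]
where $U_\fl$ is a compact open subgroup of $G(F_\fl)$, and $U^\fl$ is a compact open subgroup away from $\fl$.

Let $\phi\colon\Gamma\to\Z/N\Z$ be a homomorphism, and let $u_0\in G(F_\fl)$. By strong approximation, there is a $u\in G(F)\cap(U_\fl u_0\times U^\fl)$. The homomorphism $\phi^{u_0}(x)=\phi(uxu\inv)$ on $u\inv\Gamma u$ does not depend on the choice of $u$.

\begin{theorem}\label{inv}
Suppose that $\phi$ vanishes on the toric elements of $\Gamma$ and that $u_0$ is unipotent. Then $\phi^{u_0}=\phi$ on some congruence subgroup.
\end{theorem}

\begin{proof}
Suppose not. Shrink the group $\Gamma^*$ of Theorem~\ref{prescribed} so that both homomorphisms are defined on it. Choose a finite generating set of $\Gamma^*$ that is closed under inverses, and a movable polygon for each generator. Let $Z\subset\PP^1(F_\fl)$ be the finite set of points excluded by Lemma~\ref{special} for these polygons.

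\emph{Step 1: choice of an element $\gamma$.}
There is an $\alpha\ne0$ such that the set
\[
Y=\{\gamma\in\Gamma^* : \phi^{u_0}(\gamma)-\phi(\gamma)=\alpha\}
\]
meets every congruence subgroup. It is a coset of a subgroup of finite index, and its closure in $G(\A_f)$ contains $1$. So this closure is an open subgroup.

The elements of $D$ that preserve a given line in $F_\fl^2$ form a proper subalgebra, hence a field. So if a noncentral $\gamma$ has an eigenline in $\Gamma^*Z$, then $F[\gamma]$ is isomorphic to one of finitely many fields. Choose a prime $\mathfrak q\ne\fl$ that splits in all of them. We can find $\gamma\in Y$ with these properties:
\begin{itemize}
\item $F_{\mathfrak q}[\gamma]$ is a quadratic field extension of $F_{\mathfrak q}$;
\item $\gamma$ has two distinct eigenvalues in $1+\ell\Z_\ell$, with eigenlines $z_1$ and $z_2$;
\item $z_1$ is so close to the fixed line of $u_0$ that it is fixed by a unipotent element $u_1\ne1$ of $U_\fl u_0$.
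\end{itemize}
The first property shows that $z_2\notin\Gamma^*Z$.

For the rest of the proof, we write matrices over $F_\fl$ in a basis taken from $z_1$ and $z_2$. Then $\gamma$ is diagonal, and $u_1$ is upper triangular, with upper right entry $b\ne0$. Let $\beta(H)$ be the upper right entry of a matrix $H$. Thus $H$ preserves $z_2$ if and only if $\beta(H)=0$.

\emph{Step 2: a chain of polygons.}
Write $\gamma$ as a word in the generators, and conjugate the polygon of each letter by the part of the word before it. We obtain a chain of movable polygons from $H_0$ to $\gamma H_0\gamma\inv$, in which the last side of each polygon is the first side of the next. Since $z_2\notin\Gamma^*Z$, each of them has a parameter $w_0\in F_\fl$ at which $\beta(V_m)=0$ and $\beta(V_i)\ne0$ for $0<i<m$. Choose $e\ge0$ so that for all these polygons
\begin{equation}\label{vals}
-e\le\ord_\ell\beta(V_i)\le e\qquad(0<i<m).
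\end{equation}

For $r\ge1$, let $U(r)$ be the group of matrices in $\SL_2(\Q_\ell)$ that lie in
\[
\mat{1+\ell^{2r}\Z_\ell&\ell^{-r}\Z_\ell\\ \ell^{3r}\Z_\ell&1+\ell^{2r}\Z_\ell}.
\]
The map $\beta$ induces a homomorphism from $U(r)$ onto the cyclic group $T=\ell^{-r}\Z_\ell/\ell^r\Z_\ell$. Choose $r\ge2e-\ord_\ell b$ so large that its kernel lies in $U_\fl$. Put $\Gamma_1=G(F)\cap(U(r)\times U^\fl)$. We obtain an exact sequence
\[
1\to\Gamma_2\to\Gamma_1\to T\to0,\qquad\Gamma_2\subset\Gamma.
\]
Write $[x]$ for the image of $x\in\Gamma_1$ in $T$.

Specialize each polygon of the chain at an element of $F$ close to $w_0$. We get polygons over $F$, with the same first and last sides, that satisfy \eqref{vals} and $\ord_\ell\beta(V_m)\ge2r$. Conjugation by $\gamma$ does not change these valuations. Choose a power $\ell^k$ such that $\gamma_1=\gamma^{\ell^k}\in\Gamma_2$. Joining the conjugates of our chain by $1,\gamma,\dots,\gamma^{\ell^k-1}$, we obtain a chain with the same properties from $H_0$ to $\gamma_1H_0\gamma_1\inv$. Let $\mathcal H$ be the finite set of all its sides.

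\emph{Step 3: substituting a unit.}
The prime $\fl$ splits in $F[\gamma]$. So $F[\gamma]$ contains an element $\tau$ of norm one that is a unit away from $\fl$, and that equals $\diag(\varpi,\varpi\inv)$ at $\fl$ with $\ord_\ell\varpi>0$. Replacing $\tau$ by a power, we may assume that $\tau\in U^\fl$.

By Dirichlet's theorem, $K^1$ contains a unit $\epsilon$ of infinite order. Replacing it by a power, we may assume that $\epsilon\in1+\ell\Z_\ell$ and that $\epsilon_H\in U^\fl$ for all $H\in\mathcal H$. If $\epsilon^{\ell^i}=c+s\sqrt d$, then $\ord_\ell s$ increases by exactly one when $i$ does. Hence for every large $h$, there is a power $X=c+s\sqrt d$ of this form for which $\theta=s\varpi^{-2h}$ has valuation $e-r$. For $H\in\mathcal H$, put
\[
x_H=\tau^{-h}X_H\tau^h.
\]
At $\fl$, the diagonal entries of $x_H$ tend to $1$ and the lower left entry tends to $0$ as $h\to\infty$. The upper right entry is $\theta\beta(H)\in\ell^{-r}\Z_\ell$. Fix $h$ so large that $x_H\in\Gamma_1$ for all $H\in\mathcal H$.

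Let $(H_1,\dots,H_m)$ be a polygon of the chain. The image of $x_{H_1}\cdots x_{H_i}$ in $T$ is $\theta\beta(V_i)$. For $i=m$ this is zero. For $0<i<m$ it has valuation at most $2e-r\le\ord_\ell b$, so it generates a subgroup of $T$ that contains $b$. By \eqref{homog}, for every $t\ge1$ the product
\begin{equation}\label{word}
x_{H_1}^t\cdots x_{H_m}^t
\end{equation}
has eigenvalues $X^{\pm tm}$. It is therefore a toric element of $\Gamma_2$.

\emph{Step 4: isolating the corner.}
Let $R=\Z[\mu_{\ell^{2r}}]/(N)$, and let $\psi\colon T\to\mu_{\ell^{2r}}$ be a character with $\psi(b)\ne1$. Choose representatives $g_\sigma\in\Gamma_1$ for the elements $\sigma\in T$. For $x\in\Gamma_1$ define
\[
\chi(x)=\sum_{\sigma\in T}\psi(\sigma)\inv\,\phi\big(g_\sigma\,x\,g_{\sigma+[x]}\inv\big)\in R.
\]
Then $\chi(xx')=\chi(x)+\psi([x])\chi(x')$, so $\Gamma_1$ acts on $R$ by the affine maps $P\mapsto\psi([x])P+\chi(x)$. By hypothesis, $\chi$ vanishes on the toric elements of $\Gamma_2$.

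In particular, $x_H^{|T|}$ acts trivially. Since $|T|$ is invertible in $R$, averaging over an orbit gives a fixed point $P_H$ of $x_H$. If $\psi([x_H])\ne1$, then $1-\psi([x_H])$ is a unit of $R$, and $P_H$ is unique.

For a polygon of the chain, put $\psi_i=\psi(\theta\beta(V_i))$. By Step 3, $\psi_0=\psi_m=1$, and $\psi_i\ne1$ for $0<i<m$. So $P_{H_1}$ and $P_{H_m}$ are unique. Applying $\chi$ to \eqref{word} gives
\[
0=\sum_{i=1}^m(\psi_{i-1}^t-\psi_i^t)P_{H_i}.
\]
Sum this over $1\le t\le|T|$. The terms with $\psi_i\ne1$ cancel, and we are left with $|T|(P_{H_1}-P_{H_m})=0$. Following the chain, we conclude that $P_{\gamma_1H_0\gamma_1\inv}=P_{H_0}$.

On the other hand, $\gamma_1$ commutes with $\tau$, so it conjugates $x_{H_0}$ to $x_{\gamma_1H_0\gamma_1\inv}$. It acts on $R$ as translation by $\chi(\gamma_1)$. Therefore $\chi(\gamma_1)=0$.

This says that the Fourier coefficient at $\psi$ of the function $\sigma\mapsto\phi(g_\sigma\gamma_1g_\sigma\inv)$ vanishes whenever $\psi(b)\ne1$. Hence this function takes the same value at $b$ and at $0$. Now $g_b$ lies in $U_\fl u_1\times U^\fl=U_\fl u_0\times U^\fl$, so the two values are $\phi^{u_0}(\gamma_1)$ and $\phi(\gamma_1)$. Their difference is $\ell^k\alpha\ne0$, a contradiction.
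\end{proof}

\section{The congruence kernel and the proof of Theorem~\ref{main}}\label{proofmain}

Let $\widehat G$ be the completion of $G(F)$ with respect to its arithmetic subgroups. There is an exact sequence
\[
1\to C\to\widehat G\to G(\A_f)\to1,
\]
where the profinite group $C$ is the congruence kernel. For a set $S$ of finite primes, the $S$-congruence kernel is defined in the same way from the $S$-arithmetic subgroups. We use two results of Prasad and Rapinchuk. Both assume the Margulis--Platonov description of the normal subgroups of $G(F)$, which is a theorem for quaternion algebras \cite[Chapter~9]{PlR}.

\begin{theorem}\label{PR}\mbox{}
\begin{enumerate}
\item \textup{(\cite[Theorem~B]{PR3})} Suppose that $S$ contains no prime at which $D$ ramifies, and contains all but finitely many of the primes with a given Frobenius class in some finite Galois extension of $F$. Then the $S$-congruence kernel of $G$ is trivial.
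\item \textup{(\cite{PR1}; see also \cite{PR2})} The group of continuous characters of $C$ that are invariant under $\widehat G$ embeds in the metaplectic kernel of $G$. The latter is trivial if $F$ has a real place at which $D$ splits. In general it embeds in the dual of the group of roots of unity in $F$.
\end{enumerate}
\end{theorem}

Since $C$ is the intersection of the profinite completions of the congruence subgroups,
\[
\Hom_{\mathrm{cont}}(C,\Z/N\Z)=\varinjlim_\Gamma\Hom(\Gamma,\Z/N\Z).
\]
The group $G(\A_f)$ acts on this limit with open stabilizers. Let $W$ be the subgroup of classes represented by a homomorphism that kills the toric elements of its domain. It is stable under $G(F)$, and hence under $G(\A_f)$.

\begin{lemma}\label{central}
The group $G(\A_f)$ acts trivially on $W$.
\end{lemma}

\begin{proof}
Let $S$ be the set of primes $\fl$ allowed in Section~\ref{invariance}. Fix an odd prime $p_0$ that is unramified in $K$. Then $S$ contains all but finitely many of the primes that split in $K$ and whose norm lies in a given nonsquare class modulo $p_0$. So Theorem~\ref{PR}(1) applies to $S$.

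Write $G(\A_f)=G_S\times G^S$, where $G_S$ is the restricted product of the $G(F_\fl)$ with $\fl\in S$. Each $G(F_\fl)$ is generated by unipotent elements. By Theorem~\ref{inv}, $G_S$ acts trivially on $W$.

Let $C'$ be the quotient of $C$ dual to $W$, and let $G'$ be the corresponding quotient of $\widehat G$. The inverse image $G'_S$ of $G_S$ is a central extension of $G_S$ by $C'$. Let $E$ be the closure of its commutator subgroup. Then $E$ is normal in $G'$ and maps onto $G_S$. The group $G'/E$ is an extension of $G^S$ by the profinite group $C'/(C'\cap E)$, and $G(F)$ is dense in it. So $C'/(C'\cap E)$ is a quotient of the $S$-congruence kernel, and therefore $C'\subset E$.

If $g\in G'$ lies over $G^S$, then conjugation by $g$ multiplies each element of $G'_S$ by an element of the central subgroup $C'$. Hence it fixes every commutator in $G'_S$, and so it fixes $C'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
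A homomorphism $Q_K(\Gamma)\to\Z/N\Z$ determines an element of $W$. This element is zero exactly when the homomorphism factors through $\bar\Gamma$. So the sequence
\[
0\to\Hom(Q_K(\bar\Gamma),\Z/N\Z)\to\Hom(Q_K(\Gamma),\Z/N\Z)\to W
\]
is exact. By Lemma~\ref{central} and Theor~\ref{PR}(2), $W$ is trivial if $F=\Q$. Otherwise it is cyclic, of order dividing the number of roots of unity in $F$.

The order of $\Hom(Q_K(\Gamma),\Z/N\Z)$ is thus bounded independently of $N$. As $Q_K(\Gamma)$ is finitely generated, it is finite. Taking $N$ to be its order and dualizing, we obtain (1) and (2).
\end{proof}

\section{Toric periods of modular forms modulo $p$}\label{forms}

In this section $F=\Q$. Let $\Delta>1$ be the discriminant of $D$. The field $K$ can be any real quadratic field in which no prime factor of $\Delta$ splits. Let $\Gamma_0^\Delta(N_0)$ be the group of norm one units in an Eichler order of level $N_0$, and let $X_0^\Delta(N_0)$ be the associated Shimura curve.

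\begin{corollary}
Suppose that the prime $p$ does not divide
\[
6\Delta N_0\prod_{q\mid\Delta}(q+1)\prod_{q\mid N_0}(q-1).
\]
Then the closed geodesics belonging to $K$ span $H_1(X_0^\Delta(N_0),\F_p)$.
\end{corollary}

\begin{proof}
The factor of $\bar\Gamma$ at a prime $q\nmid6\Delta N_0$ is the perfect group $\SL_2(\Z_q)$. The other factors have order prime to $p$. So $Q_K(\bar\Gamma)$ has order prime to $p$, and we apply Theorem~\ref{main}.
\end{proof}

\begin{corollary}\label{periods}
Let $f$ be a newform of weight $2$ and trivial character, let $\cO_f$ be the ring of integers of its coefficient field, and let $\fp$ be a prime of $\cO_f$. Suppose that the mod $\fp$ Galois representation $\bar\rho$ of $f$ is absolutely irreducible. Let $\phi_f\in H^1(\Gamma_0^\Delta(N_0),\cO_f)$ be nonzero modulo $\fp$ and satisfy $T_q\phi_f=a_q(f)\phi_f$ for almost all $q$. Then $\phi_f(\gamma)\notin\fp$ for some toric $\gamma\in\Gamma_0^\Delta(N_0)$.
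\end{corollary}

\begin{proof}
If not, Theorem~\ref{main} shows that $\phi_f$ modulo $\fp$ is trivial on a principal congruence subgroup. If a prime $q$ is congruent to $1$ modulo a sufficiently divisible integer $N_1\in\fp$, then the $q+1$ coset representatives that define $T_q$ can be chosen congruent to $1$ modulo the level of that subgroup. For such $q$ we get $a_q(f)\equiv q+1\equiv2\bmod\fp$. By Chebotarev's theorem, the restriction of $\bar\rho$ to $\Q(\mu_{N_1})$ has trivial semisimplification. This contradicts absolute irreducibility.
\end{proof}

The next corollary applies to modular forms of any weight.

\begin{corollary}
Let $\Gamma$ be a congruence subgroup, and let $\mathcal M$ be a finite $\Gamma$-module on which some congruence subgroup acts trivially. If a class in $H^1(\Gamma,\mathcal M)$ restricts to zero on $\langle\gamma\rangle$ for every toric $\gamma\in\Gamma$, then it restricts to zero on a congruence subgroup.
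\end{corollary}

\begin{proof}
On a congruence subgroup that acts trivially, the class is a homomorphism that kills the toric elements. Apply Theorem~\ref{main}(1).
\end{proof}

\begin{remark}
Our argument gives no control of the conductor of the order of $K$ attached to the element $\gamma$ in Corollary~\ref{periods}. It also needs $D$ to be split at every archimedean place. If $D$ ramifies at a real place, the equation $H_1+\dots+H_m=mJ$ and the triangle inequality force all the sides of a polygon to be equal. So this method does not apply to Shimura curves over totally real fields other than $\Q$.
\end{remark}

\end{document}
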